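\documentclass[a4paper,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\est}{e_{\mathrm{st}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\divi}{div}

\title[A Blaschke--Santal\'o inequality for del Pezzo surfaces]{A Blaschke--Santal\'o inequality for K-semistable del Pezzo surfaces}
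\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, outside a bounded family, every K-semistable del Pezzo surface $X$ with quotient singularities satisfies $(-K_X)^2\cdot\est(X)<4\pi^2$, where $\est$ is the stringy Euler number. The number and the types of the singular points are arbitrary, and the constant is optimal.
\end{abstract}

\maketitle

\section{Introduction}

A klt Fano variety carries a K\"ahler--Einstein metric exactly when it is K-polystable \cite{CDS15,Tia15,LXZ22}. It is therefore natural to ask which del Pezzo surfaces with quotient singularities are K-polystable, or at least K-semistable.

The answer is known for smooth surfaces \cite{Tia90} and for their $\Q$-Gorenstein degenerations \cite{OSS16}. The remaining surfaces form infinitely many families, which are usually studied by fixing the singularities. Kim and Won showed that, for $n\geq4$, the blow-up $S_n^{n+4}$ of $\PP(1,1,n)$ at $n+4$ general points is K-stable; see \cite[Theorem 1.1]{KL25}. Kim and Lee \cite{KL25} considered surfaces $S_{n,m}^k$ with one singular point of type $\frac1{mn-1}(1,n)$, and found nine K-semistable families among them. Their reduction to a finite list rests on the following inequality. We write $\C^2/G_o$ for the germ of a singular point $o$, where $G_o$ acts freely outside the origin.

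\begin{theorem}[{\cite[Theorem 3]{Liu18}}]\label{thm:Liu}
If $X$ is a K-semistable del Pezzo surface, then $(-K_X)^2\cdot|G_o|\leq9$ for every $o\in\Sing(X)$.
\end{theorem}

This inequality treats one point at a time and does not involve the Picard number $\rho(X)$. Together with \cite{AM04}, it bounds $\rho(X)$ by a polynomial of degree five in $1/(-K_X)^2$. See \cite{Jia20} for boundedness in all dimensions. We prove an inequality that controls the Picard number and all singular points at once.

\begin{definition}
Let $\cl(G)$ be the number of conjugacy classes of a finite group $G$. The \emph{stringy Euler number} of a del Pezzo surface $X$ is
\[
\est(X)=2+\rho(X)+\sum_{o\in\Sing(X)}\bigl(\cl(G_o)-1\bigr).
\]
\end{definition}

This is the total rank of the orbifold cohomology of $X$. A point of type $\frac1r(1,a)$ contributes $r-1$. Our main result is the following, where $\mld$ denotes the minimal log discrepancy.

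\begin{theorem}\label{main}
There is a number $\epsilon_0>0$ such that every K-semistable del Pezzo surface $X$ with $\mld(X)<\epsilon_0$ satisfies
\begin{equation}\label{eq:main}
(-K_X)^2\cdot\est(X)<4\pi^2.
\end{equation}
In particular, \eqref{eq:main} holds for all K-semistable del Pezzo surfaces outside a bounded family. Moreover:
\begin{enumerate}
\item If such a surface has no nontrivial $\mathbb G_m$-action, for instance if it is K-stable, then $(-K_X)^2\cdot\est(X)<4\pi^2-10^{-3}$.
\item There are K-semistable del Pezzo surfaces $X_i$ with $\mld(X_i)\to0$ and $(-K_{X_i})^2\cdot\est(X_i)\to4\pi^2$.
\end{enumerate}
\end{theorem}

The following consequence has no exceptions.

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that every K-semistable del Pezzo surface $X$ satisfies
\[
\rho(X)+\sum_{o\in\Sing(X)}|G_o|\leq\frac{C}{(-K_X)^2}.
\]
If $g$ is an orbifold K\"ahler metric on $X$ with $\mathrm{Ric}(g)=g$, then $\mathrm{Vol}(X,g)\int_X|\mathrm{Rm}(g)|^2\leq C$.
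\end{corollary}

\begin{remark}
The surface $S_n^{n+4}$ has degree $4/n$ and Picard number $n+5$. Hence the order of growth in Corollary \ref{cor} is optimal for $\rho(X)$ alone. K-semistability is necessary, since the left side of \eqref{eq:main} equals $(n+2)^3/n$ for $\PP(1,1,n)$. We do not know any K-semistable surface that violates \eqref{eq:main}, but our proof does not cover the bounded family $\mld(X)\geq\epsilon_0$.
\end{remark}

For toric surfaces, \eqref{eq:main} is the Blaschke--Santal\'o inequality for the anticanonical polygon. The closest earlier work is that of Moraga and S\"u{\ss} \cite{MS21}. Motivated in part by \cite{HSY18}, they used the Blaschke--Santal\'o inequality to bound the normalized volume of a toric singularity in terms of the Euler characteristic of a crepant resolution.

A general del Pezzo surface has no anticanonical polygon, so we construct a substitute. We first find a conic bundle on the minimal resolution whose fibres have small anticanonical degree $w$. We then combine its degenerate fibres into one planar convex set, whose polar is large enough to account for $\est(X)$. The construction depends on the horizontal part $H$ of the reduced boundary of a complement. The resulting bounds are listed in Table \ref{table}.

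\begin{table}[ht]
\caption{Upper bounds for $(-K_X)^2\cdot\est(X)$}\label{table}
\begin{tabular}{lll}
\hline
$H$ & Bound & Reference\\
\hline\hline
zero & $4\pi^2/1.001+O(w)$ & Theorem \ref{thm:zero}\\
one section & $4\pi^2/1.001+O(w)$ & Theorem \ref{thm:one}\\
an irreducible bisection & $4\pi^2/1.001+O(\sqrt w)$ & Theorem \ref{thm:bi}\\
two sections, with a side branch & $4\pi^2/(1+\frac1{36000})+O(w)$ & Theorem \ref{thm:two}\\
two sections, without side branches & $4\pi^2$ & Theorem \ref{thm:two}\\
\hline
\end{tabular}
\end{table}

Section \ref{sect:prelim} collects the results that we use on stringy Euler numbers, K-stability, complements and convex bodies. In Section \ref{sect:main}, we relate K-semistability to areas of polar sets, construct the conic bundle, and treat the cases of Table \ref{table}. Theorem \ref{main} and Corollary \ref{cor} are proved at the end of that section.

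\section{Preliminaries}\label{sect:prelim}

All varieties are defined over $\C$. A \emph{del Pezzo surface} is a normal projective surface $X$ with quotient singularities such that $-K_X$ is ample. We write $A(v)$ for the log discrepancy of a prime divisor or a real valuation $v$ over $X$, as in \cite{JM12}.

\subsection{Stringy Euler numbers}

For a log resolution $Y\to X$ and a point $y\in Y$, let $\varphi(y)$ be the product of the numbers $1/A(C)$ over the exceptional curves $C$ through $y$. We denote integration with respect to the Euler characteristic by $\int\mathrm de$.

\begin{theorem}[{\cite{Bat99}}]\label{thm:Bat}
For every log resolution $Y$ of a del Pezzo surface $X$, we have $\est(X)=\int_Y\varphi\,\mathrm de$.
\end{theorem}

\subsection{K-stability}

Put $L=-K_X$ and $V=L^2$. We also write $L$ for its pullbacks. For a valuation $v$, let $\vol(L-tv)$ be the volume of the graded linear series of sections of $kL$ on which $v\geq kt$. Put
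\[
S(v)=\frac1V\int_0^\infty\vol(L-tv)\,\mathrm dt,\qquad \tau(v)=\sup\{t\mid\vol(L-tv)>0\}.
\]

\begin{theorem}[{\cite[Theorems A, B and C]{BJ20}}]\label{thm:BJ}
If $X$ is a K-semistable del Pezzo surface, then $S(v)\leq A(v)$ and $\tau(v)\leq3A(v)$ for every nontrivial valuation $v$ with $A(v)<\infty$.
\end{theorem}

\subsection{Complements and boundedness}

\begin{theorem}[{\cite{Sho00}, \cite[Theorem 1.1]{Bir19}}]\label{thm:compl}
There is a positive integer $N$ such that every del Pezzo surface $X$ has an effective $\Q$-divisor $\Delta_X$ for which $(X,\Delta_X)$ is log canonical and $N(K_X+\Delta_X)\sim0$.
\end{theorem}

We fix such an $N$. The constants implicit in $O(\cdot)$ depend only on $N$.

\begin{theorem}[{\cite[Proposition 4.37]{Kol13}}]\label{thm:conn}
Let $(Y,\Delta)$ be a projective log canonical surface pair with $K_Y+\Delta\sim_\Q0$. If its non-klt locus is disconnected, then exactly two prime divisors over $Y$ have log discrepancy zero.
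\end{theorem}

\begin{theorem}[{\cite{Ale94}}]\label{thm:Ale}
For every $\epsilon>0$, the del Pezzo surfaces with $\mld\geq\epsilon$ form a bounded family.
\end{theorem}

\subsection{Convex bodies}

For a closed convex set $P\subset\R^2$, possibly unbounded, let $|P|$ be its area, and let
\[
P^\circ=\{u=(u_1,u_2)\mid\langle u,m\rangle\geq-1\text{ for all }m\in P\}.
\]
We need the following refinement of the Blaschke--Santal\'o inequality, due to Meyer and Pajor.

\begin{theorem}[{\cite{MP90}}]\label{thm:MP}
Let $Q\subset\R^2$ be a convex body. Every line that bisects the area of $Q$ contains an interior point $z$ of $Q$ such that $|Q|\cdot|(Q-z)^\circ|\leq\pi^2$.
\end{theorem}

\section{Main results and proofs}\label{sect:main}

From now on, $X$ is a K-semistable del Pezzo surface.

\subsection{K-semistability and polar sets}

\begin{definition}
Let $P\subset\R^2$ be closed and convex. A vector $u\neq0$ is \emph{realized} for $P$ if there is a nontrivial valuation $v$ with $A(v)<\infty$ such that
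\begin{equation}\label{eq:real}
V-\vol\bigl(L-(A(v)+b)v\bigr)\leq2\,\bigl|\{m\in P\mid\langle u,m\rangle\leq b\}\bigr|\qquad\text{for all }b\in\R.
\end{equation}
\end{definition}

Positive multiples of a realized vector are realized. If some vector is realized, then $2|P|\geq V$. As in \cite{Fuj18,Liu18}, we will obtain \eqref{eq:real} by counting linear conditions on sections. The next proof combines the use of the Santal\'o point in \cite{MS21} with a convexity argument similar to one in \cite{Leh09}.

\begin{lemma}\label{lem:santalo}
Suppose that $2|P|\geq(1+\varepsilon)V$ with $0\leq\varepsilon\leq1$. Let $\ell_+\geq\ell_-\geq0$ be numbers such that $2|P^\circ\cap\{\pm u_2\geq0\}|\geq\ell_\pm$. If every nonzero interior point of $P^\circ$ with $u_2\geq0$ is realized, then
\[
V(\ell_++\ell_-)\leq\frac{4\pi^2}{1+\varepsilon/1000}.
\]
If $\ell_+=\ell_-$, it suffices that those with $u_2=0$ are realized.
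\end{lemma}

\begin{proof}
We may assume that $\ell_+>0$. By truncating $P^\circ$, choose a convex body $Q\subset P^\circ$ whose parts above and below the horizontal axis have areas $\ell_+/2$ and $\ell_-/2$. Let $z$ be the point given by Theorem \ref{thm:MP} on the horizontal line that bisects $Q$. Then $z$ is zero or realized.

Put $l(m)=\langle z,m\rangle$. Since $z$ is interior to $P^\circ$, we have $l>-1$ on $P$, and the sublevel sets of $l$ in $P$ are bounded. The map $m\mapsto m/(1+l(m))$ embeds $P$ in $(Q-z)^\circ$ and has Jacobian $(1+l)^{-3}$. Hence
\[
\int_P(1+l)^{-3}\leq\frac{2\pi^2}{\ell_++\ell_-}.
\]
It remains to show that the integral is at least $(1+\varepsilon/1000)V/2$. This is clear if $z=0$.

Otherwise, let $v$ realize $z$, and choose $b_0$ so that $P'=P\cap\{l\leq b_0\}$ has area $V/2$. The left side of \eqref{eq:real}, divided by $V$, is the distribution function of a probability measure with mean $S(v)-A(v)$. Thus the mean of $l$ on $P'$ is at most $S(v)-A(v)\leq0$. Jensen's inequality gives $\int_{P'}(1+l)^{-3}\geq V/2$.

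The mean of a linear function on a planar convex body is at least $\frac23\min+\frac13\max$. Hence $l<2$ on $P'$. If $l\leq5$ on $P$, then $P\setminus P'$ contributes at least $6^{-3}\varepsilon V/2$ to the integral. If not, choose $m_0\in P$ with $l(m_0)=5$. The set $\frac12(P'+m_0)\subset P$ has area $V/8$, and $2<l<\frac72$ on it. It is disjoint from $P'$ and contributes at least $V/729$. Either contribution suffices.
\end{proof}

\subsection{A conic bundle of small degree}

Let $Y\to X$ be the minimal resolution, and write $L=-(K_Y+B)$. Then $B\geq0$, so $A(C)\leq1$ for every curve $C\subset Y$. Put $\mathfrak a=\mld(X)$, and assume that $\mathfrak a<\frac1{18N}$. The value $\mathfrak a$ is attained by a curve on $Y$.

\begin{lemma}\label{lem:conic}
There is a morphism $\phi\colon Y\to\PP^1$ with general fibre $F\cong\PP^1$ such that $w=L\cdot F<9\mathfrak a$. Put $\lambda=V/(4w)$. Then, for every fibre $F_p$ and every valuation $v$,
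\begin{equation}\label{eq:lambda}
A(v)\geq\lambda\,v(F_p).
\end{equation}
In particular, $\lambda\leq1$.
\end{lemma}

\begin{proof}
Put $t=1/(3\mathfrak a)$, and let $C\subset Y$ be a curve with $A(C)=\mathfrak a$. If $K_Y+tL=(t-1)L-B$ were pseudoeffective, then Theorem \ref{thm:BJ} would give $1-\mathfrak a\leq(t-1)\tau(C)\leq1-3\mathfrak a$, which is false.

Run a $(K_Y+tL)$-minimal model program. Since $L$ is nef, it contracts only $(-1)$-curves. If it ends with a ruled surface, then the ruling satisfies $tw<2$. If it ends with $\PP^2$, then the image of $tL$ has degree less than $3$. In this case $Y\to\PP^2$ factors through $\mathbb F_1$, whose ruling satisfies $tw<3$.

Since $L$ and $F$ are nef, we have $\vol(L-bF)\geq V-2bw$ for $b\geq0$. Integration gives $S(v)\geq\lambda\,v(F_p)$, and \eqref{eq:lambda} follows from Theorem \ref{thm:BJ}.
\end{proof}

\begin{notation}
Let $D\sim_\Q L$ be the pullback of the divisor $\Delta_X$ of Theorem \ref{thm:compl}, and put $\Delta=B+D$. Then $N(K_Y+\Delta)\sim0$, and the log discrepancy of $(Y,\Delta)$ is $A_\Delta(v)=A(v)-v(D)$. Let $\Delta_h$ be the horizontal part of $\Delta$, and put $H=\lfloor\Delta_h\rfloor$.

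We have $\Delta_h\cdot F=2$ and $D\cdot F=w<\frac1{2N}$. So every component of $\Delta_h$ has coefficient at least $\frac1N-w>w$ in $B$, and is exceptional over $X$. Thus $\Supp\Delta_h$ is a simple normal crossing divisor of degree at most $2N$ over $\PP^1$. Its components are rational, and any two meet at most once. It follows that it is \'etale over $\PP^1$ outside $O(1)$ points. Let $Y'\to Y$ be the minimal sequence of blow-ups after which its union with each fibre has simple normal crossings. This sequence consists of $O(1)$ blow-ups.

Let $\Phi_p$ be the integral of $\varphi$ over the fibre of $Y'$ at $p$, and let $\Phi$ be its general value. Theorem \ref{thm:Bat} gives
\begin{equation}\label{eq:fubini}
\est(X)=2\Phi+\sum_p(\Phi_p-\Phi),\qquad
\Phi=2+\sum_{R\subset\Delta_h}(R\cdot F)\Bigl(\frac1{A(R)}-1\Bigr).
\end{equation}

Write $F_p=\sum m_iC_i$ on $Y'$. Let $\mathcal T_p$ be its dual tree, with one additional \emph{horizontal vertex} for each point of $F_p\cap\Delta_h$. For such a vertex, $C_i$ is the corresponding component of $\Delta_h$, and $m_i=0$. Put $a_i=A(C_i)$ and $a_i^\Delta=A_\Delta(C_i)\in\frac1N\Z$. An edge $ij$ is \emph{flat} if $m_ja_i^\Delta=m_ia_j^\Delta$. Put
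\[
\ell_p=\sum_{ij\text{ flat}}\frac1{a_ia_j}.
\]
\end{notation}

\begin{lemma}\label{lem:fibre}
For every $p$, we have $\Phi_p\leq\ell_p+(8N+2)/\lambda$.
\end{lemma}

\begin{proof}
Choose a component $C_0$ of multiplicity one as the root, and orient the edges away from it. For an edge $e$ from $j$ to $i$, put
\[
\kappa_e=\gcd(m_i,m_j),\qquad\sigma_e=m_ja_i-m_ia_j,\qquad\nu_e=\kappa_e-\sigma_e.
\]
The fibre is obtained from $C_0$ by blow-ups. Induction on their number gives the following rule at a vertical vertex $i\neq0$ whose incoming edge has value $\kappa$. If $m_i>\kappa$, then exactly one outgoing edge has value $\kappa$. All the other outgoing edges have value $m_i$, and they arise from blowing up points of $C_i$ that are not nodes of the fibre. At the root, all edges have value $1$.

Let $d_i$ be the valency of $i$. For a vertical vertex $i\neq0$, the rule gives
\begin{equation}\label{eq:kappa}
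\sum_{\rm out}\kappa_e-\kappa_{\rm in}=(d_i-2)m_i,\qquad
\sum_{\rm out}\frac1{\kappa_e}-\frac1{\kappa_{\rm in}}=\frac{d_i-2}{m_i}.
\end{equation}
Adjunction and $F_p\cdot C_i=0$ give $m_iL\cdot C_i=(2-d_i)m_i+\sum_{\rm out}\sigma_e-\sigma_{\rm in}$. Therefore
\[
\nu_{\rm in}-\sum_{\rm out}\nu_e=m_iL\cdot C_i\geq0.
\]
At the root, we have $\sum_{\rm out}\nu_e=2-L\cdot C_0\leq2$. On an edge ending at a horizontal vertex $i$, we have $\nu_e=m_j(1-a_i)\geq0$. Hence $\nu$ is a nonnegative combination of paths starting at the root, with total weight at most $2$.

Along such a path, $\kappa_e$ does not decrease and $\nu_e$ does not increase, so $\sigma_e$ does not decrease. Since $\sigma_e/(a_ia_j)=m_j/a_j-m_i/a_i$, the sequence $m_i/a_i$ first increases and then decreases. It lies in $[0,1/\lambda]$ by \eqref{eq:lambda}. Thus
\begin{equation}\label{eq:variation}
\sum_e\frac{\nu_e|\sigma_e|}{a_ia_j}\leq\frac4\lambda.
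\end{equation}
On the other hand, summation by parts with \eqref{eq:kappa} gives
\begin{equation}\label{eq:Phi}
\Phi_p=\sum_{i\text{ vertical}}\frac{2-d_i}{a_i}+\sum_e\frac1{a_ia_j}
=\frac2{a_0}+\sum_e\frac{\nu_e}{\kappa_e}\cdot\frac1{a_ia_j}.
\end{equation}

Define $\sigma_e^\Delta$ and $\nu_e^\Delta$ using the numbers $a_i^\Delta$. The same computation, with $K_Y+\Delta\equiv0$, shows that $\nu_e^\Delta\in[0,2]$ is the part of $\Delta_h\cdot F_p$ lying beyond $e$. So $\sigma_e-\sigma_e^\Delta=\nu_e^\Delta-\nu_e$ is the part of the horizontal degree of $D$ beyond $e$, minus the sum of the $m_iL\cdot C_i$ beyond $e$. Both terms lie in $[0,w]$, and hence $|\sigma_e-\sigma_e^\Delta|\leq w$.

If $e$ is flat, then $|\sigma_e|\leq w$ and $\nu_e\geq\frac12$, so $\nu_e/\kappa_e\leq1+2\nu_e|\sigma_e|$. Otherwise $|\sigma_e|\geq\frac1{2N}$, so $\nu_e/\kappa_e\leq2N\nu_e|\sigma_e|$. The lemma follows from \eqref{eq:variation} and \eqref{eq:Phi}.
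\end{proof}

We next describe the flat edges in coordinates, using the standard description of log discrepancies on a Berkovich line; compare \cite{BN16}. Let $s$ be a local coordinate at $p$. Over the field of Puiseux series in $s$, the generic fibre is a projective line with a coordinate $y$. On it, $\Delta_h$ consists of points $y_j$ with weights $\beta_j\in(0,1]$ of sum $2$.

Each edge of $\mathcal T_p$ parametrizes the monomial valuations at a node. If we normalize by $v(s)=1$, these are restrictions of Gauss valuations of discs $\{\ord(y-y_0)\geq x\}$. Evaluating the pluricanonical form with divisor $-N\Delta$ gives
\[
A_\Delta(v)=\mathrm{const}+x-\sum_{y_j\neq\infty}\beta_j\min\{x,\ord(y_j-y_0)\}.
\]
This function is convex on the tree of discs, and its slope in $x$ is $1$ minus the weight of the disc. So a segment on which it is constant consists of discs of weight one, and of minimizers. Minimizers lie on $\mathcal T_p$, because retraction to $\mathcal T_p$ strictly decreases the log discrepancy of any other quasi-monomial valuation \cite[Section 5]{JM12}. Thus the flat edges are exactly the images of the segments of discs of weight one. In particular, \emph{$A_\Delta(v)/v(F_p)$ takes its minimum on every flat edge}.

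Suppose that there is a flat edge. Since discs are nested or disjoint, all discs of weight one split the points $y_j$ into the same two groups. They form a single segment, the skeleton of an open annulus that separates the groups. Let $K'=\C((s'))$ be $\C((s))$ if the Galois group preserves each group, and its quadratic extension otherwise. Each of the two complementary pieces of the annulus contains a $K'$-point, namely $\infty$ or the average of its points $y_j$. Choose $y$ over $K'$ with its zero and pole at these two points. Then the segment consists of valuations
\[
v_x\Bigl(\sum c_jy^j\Bigr)=\min_j\bigl(\ord_{s'}c_j+jx\bigr).
\]
This formula also applies to the Laurent expansion on the annulus of any rational function whose horizontal poles lie in $\Delta_h$.

Let $J$ be the closed interval of parameters $x$ of the segment. In the quadratic case, conjugation reverses the segment, and we keep only one half of it. Then the $v_x$ with $x\in J$ run once through the flat edges, and
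\begin{equation}\label{eq:length}
\ell_p=\int_J\frac{\mathrm dx}{A(v_x)^2}.
\end{equation}
Indeed, for irrational $x$, the valuation $v_x$ and its restriction to $\C(X)$ have the same value group $\Z+\Z x$. In the quadratic case, this holds because $v_x$ differs from its conjugate. Hence the cone of monomial valuations at a flat node is identified, by a piecewise unimodular map, with a cone of vectors $u_2(x,1)$. Both sides of \eqref{eq:length} are twice the area of $\{A\leq1\}$ in these cones.

\begin{lemma}\label{lem:single}
If $A_\Delta=0$ on the flat edges of $\mathcal T_p$, then $V\ell_p\leq4\pi^2/1.001$.
\end{lemma}

\begin{proof}
We may assume that there is a flat edge. Put
\[
P=\{(t,r)\mid r+tx\geq-A(v_x)\text{ for all }x\in J\}.
\]
Then $|P|=\infty$. The polar $P^\circ$ lies in the closed cone over $J\times\{1\}$ and contains the points $(x,1)/A(v_x)$. So $2|P^\circ|\geq\ell_p$ by \eqref{eq:length}.

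Let $k$ be sufficiently divisible, and expand $h\in H^0(Y,kD)$ as $\sum c_{ij}s'^iy^j$. Since $v_x(D)=A(v_x)$, we have
\[
v_x(\divi h+kD)=kA(v_x)+\min\{i+jx\mid c_{ij}\neq0\}.
\]
In particular, $c_{ij}=0$ unless $(j,i)\in kP$. To make the left side exceed $k(A(v_x)+b)$, it suffices to impose $c_{ij}=0$ for the lattice points of $kP$ with $i+jx\leq kb$. Letting $k\to\infty$, we see that $v_x$ realizes $(x,1)$ for every $x$ in the interior of $J$. Now apply Lemma \ref{lem:santalo} with $\ell_+=\ell_p$, $\ell_-=0$ and $\varepsilon=1$.
\end{proof}

\subsection{Case: $H=0$.}

\begin{theorem}\label{thm:zero}
If $H=0$, then $V\est(X)\leq4\pi^2/1.001+O(w)$.
\end{theorem}

\begin{proof}
Every component $R$ of $\Delta_h$ has $A(R)\geq1/N$, so $\Phi=O(1)$. On $Y$, the equality $L\cdot R=0$ gives $R^2\geq-2/A(R)\geq-2N$. Hence $\Delta_h^2\geq-4N$.

Contract $Y$ over $\PP^1$ to a Hirzebruch surface $Z$. The image of $\Delta_h$ has class $-K_Z-cF$ with $c\geq0$, so its square is $8-4c$. Each blow-up at a point of the horizontal part lowers this square by at least $N^{-2}$. Thus $c=O(1)$, and $Y'\to Z$ contains only $O(1)$ such blow-ups. At most $Nc$ fibres of $Z$ lie in the image of $\Delta$. Since $\Delta\geq0$, the first point blown up by $Y\to Z$ in any fibre lies on that image. It follows that $\Phi_p=\Phi$ outside $O(1)$ points.

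Root $\mathcal T_p$ at the fibre of $Z$. A flat edge joins two vertical vertices, because $H=0$. It satisfies $\nu_e^\Delta=\kappa_e>0$, so it leads to a horizontal vertex. Give each edge between vertical vertices the length $1/(m_im_j)$. Blowing up a node subdivides an edge and preserves its length. Any other blow-up adds an edge of length at most one, which leads to a horizontal vertex only if the centre lies on the horizontal part. So the flat edges have total length $O(1)$.

On a flat edge we have $\kappa_e\leq2$, so the common value $a_i^\Delta/m_i$ lies in $\frac1{2N}\Z$. If it is positive, then $a_i\geq m_i/(2N)$ and $\ell_p=O(1)$. If it is zero, then infinitely many divisors over $F_p$ have $A_\Delta=0$. Since the non-klt locus of $(Y,\Delta)$ is vertical, Theorem \ref{thm:conn} shows that this happens for at most one $p$. We conclude by \eqref{eq:fubini}, Lemmas \ref{lem:fibre} and \ref{lem:single}, and $V\leq V/\lambda=4w$.
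\end{proof}

\subsection{Case: $H\neq0$.}

There are three possibilities:
\begin{itemize}
\item[(I)] $H=E$ is a section;
\item[(II)] $H=E$ is an irreducible bisection;
\item[(III)] $H=E+E'$ is a sum of two sections.
\end{itemize}
Put $a=A(E)=\ord_E(D)\leq w$. In cases (I) and (II), put $W=1/a$ and $\Omega=(-\infty,a]$. In case (III), put $a'=A(E')$, $W=1/a+1/a'$ and $\Omega=[-a',a]$.

Over $\C(E)$, choose a coordinate $y$ on the generic fibre such that the tautological point of $E$ is $y=\infty$ and the other points $y_j$ of $\Delta_h$ have sum zero. For $q\in E$ and $x\in\R$, put
\[
v_{q,x}\Bigl(\sum c_jy^j\Bigr)=\min_j(\ord_qc_j+jx),\qquad A_q(x)=A\bigl(v_{q,x}|_{\C(X)}\bigr).
\]
A disc has weight one exactly when it contains all the finite points $y_j$, and then it contains $0$. Hence the flat edges consist of valuations $v_{q,x}$. We parametrize them by intervals $J_q$ as follows.

In case (I), put $J_q=(-\infty,x_q]$ with $x_q=\min_j\ord_q(y_j)$. There are at least two distinct points $y_j$, so one of their elementary symmetric functions, say the $i$th, is nonzero. Its order at $q$ is at least $ix_q$. Therefore $\sum x_q\leq0$.

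In case (II), conjugation sends $y$ to $c/y$ for some $c\in\C(\PP^1)$. Thus $v_{q,x}$ and $v_{\bar q,\ord_q(c)-x}$ have the same restriction. Choose numbers $x_q$, almost all zero, with $x_q+x_{\bar q}=\ord_q(c)$, and put $J_q=(-\infty,x_q]$. Then $\sum x_q=0$. If $q\neq\bar q$, we take $v_{q,x_q}$ to be a component of the fibre of $Y$ meeting $E$, so that $A_q(x_q)\leq1$.

In case (III), put $J_q=\R$.

In all cases, $A_q$ is piecewise linear on $J_q$ and has slope $-a$ near $-\infty$. In case (III), it has slope $a'$ near $+\infty$. Let $\delta_q\in\frac1N\Z_{\geq0}$ be the local intersection number of $\Delta-E$ and $E$ at $q\in Y$. By \eqref{eq:length}, and by adjunction and the invariance of the different under crepant pullback, we have
\begin{equation}\label{eq:data}
\ell_p=\sum_{q\mapsto p}\int_{J_q}\frac{\mathrm dx}{A_q^2},\qquad
A_\Delta(v_{q,x})=1-\delta_q\ \text{ for }x\in J_q,\qquad\sum_q\delta_q=2.
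\end{equation}

Call $q$ \emph{defective} if $A_q>1$ on all of $J_q$.

\begin{lemma}\label{lem:defect}
A defective point $q$ can only be one of the two ramification points of $E\to\PP^1$ in case (II). It satisfies $\min_{J_q}A_q\leq1+2a$.
\end{lemma}

\begin{proof}
Unramified points in case (II) are not defective, by the choice of $x_q$. For any other $q$, let $C$ be the vertical curve of $Y'$ that meets $E$ at $q$. Then $\ord_C=v_{q,x}$ for some $x\in J_q$. If $C$ comes from $Y$, then $A(C)\leq1$.

Otherwise, in cases (I) and (III), another component $R$ of $\Delta_h$ passes through $q$, and $C$ comes from the blow-up of $q$. Then $A(C)=a+A(R)\leq1$. In case (II), the curve $E\subset Y$ passes through a node of the fibre or is simply tangent to it. One or two blow-ups, respectively, give $A(C)\leq1+a$ or $A(C)\leq1+2a$.
\end{proof}

If $q$ is not defective, put $I_q=\{x\in J_q\mid A_q(x)\leq1\}$. This is a nonempty finite union of compact intervals, and it is $\{0\}$ for almost all $q$. If $q$ is defective, let $I_q$ consist of one point at which $A_q\leq1+2a$. Put
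\[
g_q=\int_{I_q}\frac{\mathrm dx}{A_q^2},\qquad e_*=2W+\sum_qg_q.
\]

\begin{lemma}\label{lem:estar}
We have $\est(X)\leq e_*+O(1/\lambda)$.
\end{lemma}

\begin{proof}
Call $p$ ordinary if $\Supp\Delta_h$ is \'etale over $p$ and $\delta_q=0$ for all $q\mapsto p$. All but $O(1)$ points are ordinary. Over an ordinary point, the minimum of $A_\Delta(v)/v(F_p)$ is $1$, so every component of the fibre satisfies $1\geq a_i\geq a_i^\Delta\geq m_i$. All these numbers equal $1$. Thus every node of the fibre gives a flat edge on which $A_q=1$, and it contributes $1$ to $\Phi_p-\Phi$. Hence $\Phi_p-\Phi\leq\sum_{q\mapsto p}g_q$.

For the other points $p$, we estimate the part of $\ell_p$ on which $A_q>1$. The unbounded edges in $J_q$ contribute at most $W$. A flat edge between two vertical curves from $Y$ contributes nothing, since $A_q\leq1$ at its ends. If $q$ is ramified, we use here that $\kappa_e=\nu^\Delta_e=2$, so that both multiplicities are even. There remain $O(1)$ edges, each of length at most $4$ in $x$. By Lemma \ref{lem:fibre},
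\[
\Phi_p\leq\sum_{q\mapsto p}(W+g_q)+O(1/\lambda).
\]
Now use \eqref{eq:fubini}. In cases (I) and (III), we have $\Phi=W+O(1)$. In case (II), we have $\Phi=2W$, and each of the two branch points contributes a term $-W$.
\end{proof}

We now construct the convex sets. For $t\in\Omega$, put
\[
\psi_q(t)=\inf_{x\in J_q}\bigl(A_q(x)+tx\bigr),\qquad f(t)=2+\sum_q\bigl(\psi_q(t)-1\bigr).
\]
The functions $\psi_q$ are concave, and almost all of them equal $1$. They imitate the divisorial polytope of a surface with a $\mathbb G_m$-action \cite{IS17}. Define convex subsets of $\Omega\times\R$ by
\[
P_q=\{-\psi_q(t)\leq r\leq f(t)-\psi_q(t)\},\qquad P_*=\{|r|\leq f(t)/2\}.
\]

\begin{lemma}\label{lem:realized}
Every nonzero interior point of $P_q^\circ$ with $u_2\geq0$ is realized for $P_q$. Every nonzero interior point of $P_*^\circ$ with $u_2=0$ is realized for $P_*$. Moreover, $f(a)\geq0$ and $|P_q|=|P_*|\geq V/2$. In cases (I) and (II), this area is infinite.
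\end{lemma}

\begin{proof}
Let $k$ be sufficiently divisible. Expand $h\in H^0(Y,kD)$ at $y=\infty$ as $\sum c_jy^j$, where $c_j\in\C(E)$ and $t=j/k\in\Omega$. For $c_j\neq0$, put $r_q=\ord_q(c_j)/k-1+\delta_q$. By \eqref{eq:data}, we have $v_{q,x}(D)=A_q(x)-1+\delta_q$. Hence
\begin{equation}\label{eq:value}
v_{q,x}(\divi h+kD)=k\Bigl(A_q(x)+\min_j(r_q+tx)\Bigr)\qquad\text{for }x\in J_q.
\end{equation}
The left side is nonnegative, so $r_q\geq-\psi_q(t)$ for every $q$. Since $\divi c_j$ has degree zero and $\sum\delta_q=2$, we get $\sum_q(r_q+\psi_q(t))=f(t)$. Thus $(t,r_q)\in P_q$. As $L$ is semiample, some $h$ has $c_{ka}\neq0$, and so $f(a)\geq0$.

Fix $q$. Each point of $P_q\cap\frac1k\Z^2$ corresponds to one coefficient of one $c_j$ in its Laurent expansion at $q$. Require these coefficients to vanish for all points with $r+tx\leq b$. Then \eqref{eq:value} exceeds $k(A_q(x)+b)$. Letting $k\to\infty$, we see that $v_{q,x}$ realizes $(x,1)$ whenever $x\in J_q$ and the sets $P_q\cap\{r+tx\leq b\}$ are bounded. They are bounded when a positive multiple of $(x,1)$ is interior to $P_q^\circ$.

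The same count shows that $\ord_E$ realizes $(-1,0)$, and that $\ord_{E'}$ realizes $(1,0)$ in case (III). In particular, $|P_q|\geq V/2$. This settles the assertion about $P_q$ in case (III).

In cases (I) and (II), we have $\psi_{q'}(t-1)\geq\psi_{q'}(t)-x_{q'}$ for all $q'$, and $\sum x_{q'}\leq0$. Hence translation by $(-1,x_q)$ maps $P_q$ into itself. Therefore $|P_q|=\infty$ and $P_q^\circ\subset\{u_1\leq x_qu_2\}$, so all the required vectors have been treated.

Finally, $P_*$ and $P_q$ have the same projection to the $t$-axis, and their vertical sections have equal lengths. This gives the assertions about $P_*$.
\end{proof}

Put $\gamma=1$ if no point is defective, and $\gamma=(1+4a/\lambda)^2$ otherwise. The next lemma combines any number of fibres into one half-plane. Its proof uses monotone transport, as in the usual proof of the Pr\'ekopa--Leindler inequality.

\begin{lemma}\label{lem:merge}
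Let $\Sigma\subset E$, let $\theta\in\{\frac12,1\}$, and put $g=\theta\sum_{q\in\Sigma}g_q$. Suppose that $g_q\leq g$ for all $q\in\Sigma$. Put
\[
\psi=1+\theta\sum_{q\in\Sigma}(\psi_q-1),\qquad\Pi=\{(t,r)\in\Omega\times\R\mid r\geq-\psi(t)\}.
\]
Then $2|\Pi^\circ\cap\{u_2\geq0\}|\geq(W+g)/\gamma$.
\end{lemma}

\begin{proof}
For $q\in\Sigma$, choose a nondecreasing map $\xi_q\colon[0,1]\to I_q$ that satisfies $\xi_q'=g_qA_q(\xi_q)^2$ away from finitely many jumps. If $g>0$, put $\omega_q=\theta g_q/g$. Then $\omega_q\leq\theta$ and $\sum\omega_q=1$. Define functions on $[0,1]$ by
\[
\xi=\theta\sum_{q\in\Sigma}\xi_q,\qquad\alpha=\sum_{q\in\Sigma}\omega_qA_q(\xi_q),
\]
with $\alpha=1$ if $g=0$. By \eqref{eq:lambda}, we have $\lambda\leq\alpha\leq1$.

The number $1-A_q(\xi_q)$ is nonnegative unless $q$ is defective. There are at most two defective points, and at each of them this number is at least $-2a$ and $g_q=0$. Therefore
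\[
\psi(t)\leq1-\theta\sum_{q\in\Sigma}\bigl(1-A_q(\xi_q)\bigr)+t\xi\leq\sqrt\gamma\,\alpha+t\xi.
\]
So $\Pi^\circ$ contains the points $(\xi,1)/(\sqrt\gamma\,\alpha)$. The Cauchy--Schwarz inequality gives
\[
\xi'=g\sum_{q\in\Sigma}\omega_qA_q(\xi_q)^2\geq g\alpha^2.
\]
Hence twice the area of the sectors swept out by these points is $\int_0^1\xi'/(\gamma\alpha^2)\geq g/\gamma$.

The set $\Pi^\circ$ also contains the triangle with vertices $0$, $(-1/a,0)$ and $(\xi(0),1)/\sqrt\gamma$. In case (III), it contains the triangle with vertices $0$, $(1/a',0)$ and $(\xi(1),1)/\sqrt\gamma$ as well. These triangles do not overlap the sectors, and twice their total area is $W/\sqrt\gamma\geq W/\gamma$.
\end{proof}

\begin{proposition}\label{prop:star}
If $2|P_*|\geq(1+\varepsilon)V$ with $0\leq\varepsilon\leq1$, then
\[
Ve_*\leq\frac{4\pi^2\gamma}{1+\varepsilon/1000}.
\]
\end{proposition}

\begin{proof}
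Suppose first that $g_q\geq\sum_{q'\neq q}g_{q'}$ for some $q$. Apply Lemma \ref{lem:merge} with $\theta=1$ to $\Sigma=\{q\}$ and, after reflection in the horizontal axis, to $\Sigma=E\setminus\{q\}$. By Lemma \ref{lem:realized}, we may then apply Lemma \ref{lem:santalo} to $P_q$ with
\[
\ell_+=\frac{W+g_q}\gamma,\qquad\ell_-=\frac{W+\sum_{q'\neq q}g_{q'}}\gamma.
\]
Otherwise, Lemma \ref{lem:merge} applies to $\Sigma=E$ with $\theta=\frac12$, and then $\psi=f/2$. We apply Lemma \ref{lem:santalo} to $P_*$ with $\ell_+=\ell_-=e_*/(2\gamma)$.
\end{proof}

\subsubsection{Case: one section}

\begin{theorem}\label{thm:one}
In case (I), we have $V\est(X)\leq4\pi^2/1.001+O(w)$.
\end{theorem}

\begin{proof}
We have $\gamma=1$ by Lemma \ref{lem:defect}, and $|P_*|=\infty$ by Lemma \ref{lem:realized}. Apply Proposition \ref{prop:star} with $\varepsilon=1$, and then Lemma \ref{lem:estar}.
\end{proof}

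\subsubsection{Case: an irreducible bisection}

\begin{theorem}\label{thm:bi}
In case (II), we have $V\est(X)\leq4\pi^2/1.001+O(\sqrt w)$.
\end{theorem}

\begin{proof}
Here $w=2a$. If no point is defective, or if $\lambda\geq\sqrt w$, then $\gamma=1+O(\sqrt w)$, and we argue as in Theorem \ref{thm:one}. So assume that some point is defective and that $\lambda<\sqrt w$. Then $V/a=8\lambda<8\sqrt w$.

Let $|I_q|$ be the length of $I_q$. Evaluating at $\min I_q$ gives $\psi_q(a)\leq1+a(x_q-|I_q|)$, with an additional term $2a$ if $q$ is defective. Since $f(a)\geq0$ and $\sum x_q=0$, we get $a\sum|I_q|\leq2+4a$. If $\delta_q<1$, then $A_q\geq1/N$ by \eqref{eq:data}. Therefore
\[
V\Bigl(2W+\sum_{\delta_q<1}g_q\Bigr)=O(V/a)=O(\sqrt w).
\]

We have $\delta_q=\delta_{\bar q}$ and $\sum\delta_q=2$. So two points with $\delta_q=1$ in different fibres must be the two ramification points. One of these is defective and has $g_q=0$. Hence the points with $\delta_q=1$ and $g_q>0$, if there are any, lie over a single point $p$. The sum of their $g_q$ is at most $\ell_p$, and we conclude by Lemmas \ref{lem:single} and \ref{lem:estar}.
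\end{proof}

\subsubsection{Case: two sections}

In case (III), the surface $Y'$ is $Y$ or its blow-up at $E\cap E'$, and every curve on $Y'$ has $A\leq1$. In each fibre, the flat edges form the chain that joins $E$ to $E'$. A \emph{side branch} is a connected component of the union of the remaining curves of the fibre.

\begin{theorem}\label{thm:two}
Suppose that we are in case (III).
\begin{enumerate}
\item If there are no side branches, then $X$ has a nontrivial $\mathbb G_m$-action and $V\est(X)\leq4\pi^2$.
\item If there is a side branch, then $V\est(X)\leq4\pi^2/(1+\frac1{36000})+O(w)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\gamma=1$. Root each fibre at the component meeting $E$. Along the chain, $\kappa_e$ does not decrease and ends with the value $1$, so it is constant. By the rule in the proof of Lemma \ref{lem:fibre}, each side branch contracts to a smooth point. This point lies on only one component of the chain, and not on $E\cup E'$. Let $Y'\to Z$ contract all side branches. The surface $Z$ is obtained from a ruled surface with two disjoint sections by blowing up fixed points of the fibrewise $\mathbb G_m$-action.

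If $Y'=Z$, then this action descends to $X$. Moreover, $\Phi=W$ and $\Phi_p=\ell_p=W+g_q$, because $A_q\leq1$ at all vertical vertices. Thus $\est(X)=e_*$, and (1) follows from Proposition \ref{prop:star} with $\varepsilon=0$.

Otherwise, let a side branch be attached to a component $C$. Let $Z_1\to Z$ be the first blow-up of this branch, with exceptional curve $C_1$. Denote the pushforwards of $L$ by $L_Z$ and $L_{Z_1}$; both are nef. Comparing canonical divisors shows that $L_{Z_1}$ is the pullback of $L_Z$ minus $\mu C_1$, where
\[
\mu=1+A(C)-A(C_1)\geq A(C).
\]
By Lemma \ref{lem:conic}, we have both $A(C)\geq V/(4w)$ and $A(C)\geq\mathfrak a>w/9$. Hence $\mu^2\geq V/36$, and
\[
L_Z^2=L_{Z_1}^2+\mu^2\geq\Bigl(1+\frac1{36}\Bigr)V.
\]
The morphism $Y'\to Z$ is an isomorphism at the centres of the valuations $v_{q,x}$. So the count in Lemma \ref{lem:realized} also applies to the sections of the pushforward of $kD$, and gives $2|P_*|\geq L_Z^2$. Now (2) follows from Proposition \ref{prop:star} with $\varepsilon=\frac1{36}$ and Lemma \ref{lem:estar}.
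\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
We have $w<9\mld(X)$ and $4\pi^2/(1+\frac1{36000})<4\pi^2-10^{-3}$. Hence, for sufficiently small $\epsilon_0$, Theorems \ref{thm:zero}, \ref{thm:one}, \ref{thm:bi} and \ref{thm:two} give $V\est(X)<4\pi^2-10^{-3}$, except in the situation of Theorem \ref{thm:two}(1). There $X$ has a $\mathbb G_m$-action and $V\est(X)\leq4\pi^2$. The last inequality is strict because its left side is rational. This proves \eqref{eq:main} and (1). The surfaces with $\mld\geq\epsilon_0$ are bounded by Theorem \ref{thm:Ale}.

For (2), let $Q_i$ be the convex hull of the primitive vectors in $\Z^2$ of length at most $i$, and let $X_i$ be the toric del Pezzo surface defined by its face fan. Since $Q_i=-Q_i$, the barycentre of $Q_i^\circ$ is the origin. So $X_i$ is K-semistable \cite[Section 7]{BJ20}. We have $(-K_{X_i})^2=2|Q_i^\circ|$ and $\est(X_i)=2|Q_i|$.

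If $u,u'$ is a basis of $\Z^2$, then $ku+u'$ is primitive for all $k$. It follows that $Q_i/i$ converges to the unit disc, and so $(-K_{X_i})^2\est(X_i)\to4\pi^2$. Finally, $(-K_{X_i})^2\to0$, so $\mld(X_i)\to0$ by Theorem \ref{thm:Ale}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The number $V\est(X)$ is bounded in a bounded family. By Theorem \ref{main}, it is therefore bounded on all K-semistable del Pezzo surfaces. A finite subgroup $G\subset\mathrm{GL}_2(\C)$ has an abelian subgroup of index at most $60$. Its irreducible representations thus have dimension at most $60$, so $|G|\leq3600\cl(G)$. Since $\cl(G_o)\geq2$, we get $\rho(X)+\sum|G_o|\leq7200\,\est(X)$, which proves the first assertion.

If $\mathrm{Ric}(g)=g$, then $\mathrm{Vol}(X,g)=2\pi^2V$. By the Gauss--Bonnet formula for Einstein orbifolds, $\int_X|\mathrm{Rm}(g)|^2$ is a universal positive multiple of the orbifold Euler number. This number is at most $\est(X)$, which proves the second assertion.
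\end{proof}

\end{document}
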